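\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\dif{{\rm d}}\def\e{{\rm e}}\def\i{{\rm i}}\def\eps{\varepsilon}\def\p{\partial}
\def\mR{\mathbb R}\def\mC{\mathbb C}\def\mE{\mathbb E}\def\mP{\mathbb P}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Strong solutions with critical interactions]{Strong well-posedness and its failure for planar SDEs and particle systems with critical interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit autonomous drift $b\in L^2(\mR^2)$ for which $\dif Z=b(Z)\dif t+\dif B$ is weakly well-posed but has no strong solution, whatever the initial law. The drift is compactly supported, smooth outside one point and of arbitrarily small norm. Thus the Krylov--R\"ockner theorem, which extends to the critical space $L^d$ when $d\geq3$, fails at the critical exponent in the plane, and so does its version for particle systems. In the opposite direction, we prove pathwise uniqueness for the Keller--Segel particle system with sufficiently many particles. In the subcritical regime this gives unique global strong solutions. Both results come from a sharp dichotomy for weak spiral sinks, in which pathwise uniqueness is decided by whether the angle between the drift and the inward radial direction is below or above $\pi/4$.
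\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We identify $\mR^2$ with $\mC$, so that $z/|z|^2=1/\bar z$. Let $K:\mC\to\mC$ be odd and smooth outside the origin, with $K(0)=0$. Consider the system of $N$ particles
\begin{align}\label{PS}
\dif X^i_t=\frac1N\sum_{j\neq i}K(X^i_t-X^j_t)\,\dif t+\sqrt2\,\dif W^i_t,\qquad i=1,\dots,N,
\end{align}
where the $W^i$ are independent planar Brownian motions. For $N=2$, the process $Z=(X^1-X^2)/2$ solves
\begin{align}\label{SDE}
\dif Z_t=b(Z_t)\,\dif t+\dif B_t,
\end{align}
with $b(z)=K(2z)/2$ and a standard Brownian motion $B$. A \emph{solution}, possibly up to a stopping time, is a continuous adapted process along which every drift term is a.s.\ integrable in time and which satisfies the equation. It is \emph{strong} if it is a function of the initial value and the noise.

Krylov and R\"ockner \cite{KR} proved that \eqref{SDE} has a unique strong solution in $\mR^d$, $d\geq 2$, when $b\in L^p$ with $p>d$. Hao, R\"ockner and Zhang \cite{HRZ} carried this over to particle systems with $L^p$-kernels, and built their theory of strong propagation of chaos on it. The classical planar kernels, however, have size $1/|x|$ and lie on the scaling threshold $p=d=2$. This paper concerns strong well-posedness on that threshold.

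\subsection{Strong solutions at the critical exponent}
We recall what is known about two questions.

\medskip
{\bf Critical drifts.} For $d\geq3$, Krylov \cite{Kr21} proved strong well-posedness for $b\in L^d$. R\"ockner and Zhao \cite{RZ} treated time dependent critical drifts, and \cite{Kr23,KM} cover Morrey and form-bounded classes. These results assume $d\geq3$, and to our knowledge the case $b\in L^2(\mR^2)$ has remained open. The counterexamples to strong existence that we know are of a different kind. Tsirelson's drift \cite{Ts} depends on the past, Barlow's example \cite{Ba} has a rough diffusion coefficient, and the drifts of Hess-Childs and Rowan \cite{HR} are time dependent distributions.

\medskip
{\bf Critical particle systems.} For the Biot--Savart kernel and for Coulomb repulsion the particles never meet, and pathwise uniqueness follows (see \cite{Os,FM} for vortices). For the Keller--Segel kernel
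\begin{align}\label{KS}
K(x)=-\frac{\chi}{2\pi}\,\frac{x}{|x|^2},\qquad\chi>0,
\end{align}
pairs of particles do collide, for every $\chi$ and $N$. Fournier and Jourdain \cite{FJ} constructed weak solutions. The Markov process and its collisions were then studied through Dirichlet forms by Cattiaux and P\'ed\`eches \cite{CP}, Fournier and Tardy \cite{FT} and Tardy \cite{Ta}. The mean-field limit is treated in \cite{FJ,BJW}. To our knowledge, pathwise uniqueness and strong existence were not known for any $\chi>0$ and $N\geq2$.

\subsection{Main results}
A dot denotes the derivative $r\frac{\dif}{\dif r}$. We work with the following drifts.
\begin{enumerate}[{\bf (H)}]
\item $b(0)=0$ and $b(z)=-\lambda(|z|)/\bar z$ for $z\neq0$. Here $\lambda=a+\i c$ is smooth on $(0,\infty)$ and constant for large $r$, with $a\geq0$ and $|\lambda|\leq\frac14$. Moreover, for some $r_0\in(0,1)$ and $\vartheta\in(-\frac\pi2,\frac\pi2)$, we have on $(0,r_0]$
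\begin{align}\label{ell}
\lambda=\e^{\i\vartheta}\ell,\qquad \ell>0,\qquad 0\leq\dot\ell\leq\ell^2,\qquad|\ddot\ell|\leq\ell^2.
\end{align}
\end{enumerate}
Near the origin, $\vartheta$ is the angle between $b$ and the inward radial direction. Constant $\lambda$ is allowed, and $\vartheta=0$ then corresponds to \eqref{KS}.

\begin{theorem}\label{T1}
Under {\bf (H)}, SDE \eqref{SDE} has a weak solution, unique in law, for every initial law. If $|\vartheta|\neq\frac\pi4$, there is an $\eps_0=\eps_0(\vartheta)>0$ such that the following holds whenever $\ell(0+)<\eps_0$.
\begin{enumerate}[(i)]
\item If $|\vartheta|<\frac\pi4$, then pathwise uniqueness holds and the solution is strong.
\item If $|\vartheta|>\frac\pi4$ and $a(r)\log(1/r)\geq3$ for small $r$, then for every initial law pathwise uniqueness fails and there is no strong solution.
\end{enumerate}
\end{theorem}

Part (ii) allows $\ell$ to vanish logarithmically at the origin, which is enough to reach $L^2$. Fix a smooth $\mathfrak c:\mR_+\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

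\begin{corollary}\label{C1}
For $0<2\rho\leq\e^{-20}$, let
\begin{align}\label{Ex}
b(z)=-(3+4\i)\,\frac{z}{|z|^2\log(1/|z|)}\,\mathfrak c\big(|z|/\rho\big).
\end{align}
Then $\|b\|_{L^2}^2\leq50\pi/\log\frac1{2\rho}$. For every initial law, SDE \eqref{SDE} has a weak solution which is unique in law, and it has no strong solution.
\end{corollary}

Indeed, \eqref{ell} holds with $\ell(r)=5/\log(1/r)$ and $\cos\vartheta=\frac35<\cos\frac\pi4$.

\begin{remark}\rm
The drift \eqref{Ex} lies in the Lorentz space $L^{2,q}$ for every $q>1$. The failure is not tied to an exceptional starting point, since it occurs for smooth initial densities too. In $\mR^d$, the field $(b(x_1,x_2),0,\dots,0)$ has arbitrarily small critical Morrey norm $\sup_{x,r}r^{2-d}\int_{B_r(x)}|b|^2$, and pathwise uniqueness fails for it. Its mixed integrability exponents $(2,2,\infty,\dots,\infty)$ lie on the boundary of the range treated in \cite{HRZ}.
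\end{remark}

Next we turn to the particle system. A \emph{triple collision} is a time at which three particles coincide.

\begin{theorem}\label{T2}
Let $K$ be odd and smooth outside the origin. In (i) and (ii), assume that $K(x)=-(\alpha+\i\beta)/\bar x$ near the origin, with $\alpha>0$. Put $\vartheta=\arg(\alpha+\i\beta)$, and let $N\geq2$ satisfy $2N\eps_0(\vartheta)>|\alpha+\i\beta|$.
\begin{enumerate}[(i)]
\item If $|\beta|<\alpha$, then two solutions of \eqref{PS} with the same initial value and the same noise coincide up to the first triple collision.
\item If $|\beta|>\alpha$ and $K$ has compact support, then pathwise uniqueness fails before the first triple collision, for every initial configuration of distinct points.
\item There is a compactly supported $K\in L^2(\mR^2)$ for which the conclusion of (ii) holds for every $N\geq2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C2}
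There is an absolute constant $C_*$ such that, for every $\chi>0$ and $N\geq C_*\chi$, pathwise uniqueness holds for the Keller--Segel system \eqref{PS}, \eqref{KS} up to the first triple collision. Suppose that $\chi<8\pi$, and that the initial positions are i.i.d.\ with an atomless law having a finite first moment. Then for all large $N$ there is a unique global strong solution.
\end{corollary}

\begin{remark}\rm
The threshold has a simple explanation when $\lambda$ is a small constant. Away from the origin the flow preserves area. Per unit of the clock $\int\dif t/|Z|^2$, it stretches a small vector at logarithmic rate about $|\lambda|^2/2$. The sink contracts that vector at an average rate about $a^2$. The balance is $(c^2-a^2)/2$. It recalls the change of sign of the Lyapunov exponent of planar isotropic Brownian flows, which occurs when the potential and solenoidal parts have equal strength \cite{LJ,GV}.
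\end{remark}

\begin{remark}\rm
We do not decide the borderline case $|\vartheta|=\pi/4$, the Keller--Segel system with $N<C_*\chi$, or uniqueness beyond a triple collision.
\end{remark}

\subsection{Structure of the paper}
Section 2 contains It\^o's formula across the origin, weak well-posedness and Zvonkin's transformation \cite{Zv}. The usual argument bounds the effect of the transformed diffusion coefficient by a multiple of $\int|b(Z_t)|^2\dif t$. Here this integral is infinite once $Z$ reaches the origin, so we have to find the sign of that effect. This is done in Section 3, with a Lyapunov function for a pair of solutions. Its angular corrector follows Khasminskii's approach to Lyapunov exponents \cite{Kh}. Sections 4 and 5 derive uniqueness and non-uniqueness from it.

For an It\^o process $U$, we write $\cA U$ for the density of its drift and $\Gamma(U)$ for the density of its quadratic variation. The letter $C$ denotes constants that may change from line to line.

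\section{Preliminaries}

\subsection{It\^o's formula across the origin}
The test functions in the next lemma are those used for \eqref{KS} in \cite{FJ}.

\begin{lemma}\label{L1}
Let $\dif Z=v\,\dif t+\dif B$ in $\mC$, with $\int_0^T|v|\dif t<\infty$ a.s.
\begin{enumerate}[(i)]
\item We have $\int_0^T|Z|^{-1}\dif t<\infty$ a.s. It\^o's formula holds for every continuous $h$ which is $C^2$ outside $0$ and such that $|\nabla h|+|z||\nabla^2h|$ is bounded on bounded sets.
\item If $Z\cdot v\geq-a^*-C|Z|$ and $0\leq 2a^*<\gamma<1$, then $\int_0^T|Z|^{\gamma-2}\dif t<\infty$ a.s.
\item If $-\frac14\leq Z\cdot v\leq0$, then
\begin{align}\label{mom}
\mE\int_0^T|Z|^{-5/4}\dif t\leq C\big(\mE|Z_0|^2+T\big)^{3/8}.
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\gamma\in(0,1]$, the function $h_\eps(z)=(|z|^2+\eps)^{\gamma/2}$ satisfies
$$
\cA h_\eps(Z)\geq\gamma\,(|Z|^2+\eps)^{\gamma/2-1}\big(\tfrac\gamma2+Z\cdot v\big).
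$$
We localize, take expectations and let $\eps\downarrow0$. For $\gamma=1$ the term containing $v$ is at most $|v|$ in modulus, and we obtain the first claim of (i). In particular $Z$ spends no time at $0$. The same argument gives (ii), because $|Z|^{\gamma-1}$ is integrable by (i). With $\gamma=\frac34$ and $\cA|Z|^2\leq2$ it gives (iii).

If $h$ is as in (i), its mollifications have gradients bounded by $C$ and Hessians bounded by $C/|z|$ on bounded sets. It\^o's formula follows by dominated convergence.
\end{proof}

\subsection{Weak well-posedness}

\begin{proposition}\label{P1}
Under {\bf (H)}, SDE \eqref{SDE} has a weak solution, unique in law, for every initial law. Moreover, let $(X^n,Y^n,B^n)$ be pairs of solutions driven by $B^n$, with convergent deterministic initial values. Then their laws are tight, and every limit point is again a pair of solutions driven by one Brownian motion.
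\end{proposition}

\begin{proof}
Let $b_n$ be $b$ itself or the smooth field $(1-\mathfrak c(n|z|))b(z)$. Let $Z^n$ solve the corresponding SDE, with convergent deterministic initial values. By \eqref{mom}, $\mE\int_0^T|b_n(Z^n)|^{5/4}\dif t$ is bounded, so the laws are tight. The part of the drift integral coming from $\{|Z^n|<\eps\}$ has expectation at most $C\eps^{1/4}$. By Fatou's lemma this bound also holds for the limit points. Since $b_n\to b$ locally uniformly outside $0$, the limit points are solutions. This proves existence from each point, as well as the last assertion. General initial laws are obtained by conditioning.

For uniqueness, let $\beta^1+\i\beta^2=\int(\bar Z/|Z|)\dif B$, which is a planar Brownian motion. Then $\varrho=|Z|^2$ solves
$$
\dif\varrho=2\sqrt\varrho\,\dif\beta^1+\big(2-2a(\sqrt\varrho)\big)\dif t .
$$
The drift is one-sided Lipschitz, because $a$ is nondecreasing near $0$. By the Yamada--Watanabe theorems \cite[Chapter IX]{RY}, $|Z|$ is a fixed functional of $(|Z_0|,\beta^1)$. Also, $\beta^2$ is a Brownian motion for the filtration $\cG_t=\cF_t\vee\sigma(\beta^1)$. Where $Z\neq0$,
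$$
\dif\arg Z=|Z|^{-1}\dif\beta^2-c(|Z|)|Z|^{-2}\dif t .
$$
Hence, for $n\in\mathbb Z$, on the $\cG_0$-measurable event that $Z$ has no zero in $[s,t]$,
\begin{align}\label{ang}
\mE\big[\e^{\i n\arg Z_t}\,\big|\,\cG_s\big]=\e^{\i n\arg Z_s}\exp\Big\{-\int_s^t\big(\tfrac{n^2}2+\i nc(|Z_r|)\big)|Z_r|^{-2}\dif r\Big\}.
\end{align}

Suppose that $Z_t\neq0$ and that $Z$ has a last zero $s_0$ in $[0,t]$. The drift of $|Z|$ is at most $1/(2|Z|)$. Starting from the last time before $s_0+h$ at which $|Z|\leq\sqrt h$, and using L\'evy's modulus of continuity, we get $|Z_{s_0+h}|^2\leq Ch\log(1/h)$ for small $h$. Thus $\int_{s_0}^t|Z|^{-2}\dif r=\infty$. Letting $s\downarrow s_0$ along rationals in \eqref{ang} shows that, on this event, $\arg Z_t$ is uniform given $\cG_0$. If $Z$ has no zero in $[0,t]$, we use \eqref{ang} with $s=0$.

So the law of $Z_t$ given $\cF_0$ is a kernel in $Z_0$ which does not depend on the solution. The same argument applies after any time shift, and this determines all finite-dimensional distributions.
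\end{proof}

\subsection{Zvonkin's transformation}
From now on, a smallness condition on $\ell$ refers to $(0,r_0]$. When $\ell(0+)$ is small, it is achieved by decreasing $r_0$.

\begin{lemma}\label{L2}
Assume {\bf (H)} and $\ell\leq\frac1{100}\cos\vartheta$. There is a function $\mu:(0,r_0]\to\mC$ with
\begin{align}\label{mu}
|\mu-\lambda|\leq3\ell^2,\qquad|\dot\mu|\leq C\ell^2,\qquad\Re\mu>0,
\end{align}
where $C$ is absolute, and with the following property. If $\dot g=\mu g$ and $g(r_0)=1$, then $\Phi(z):=z\,g(|z|)$ satisfies $\frac12\Delta\Phi+b\cdot\nabla\Phi=0$ for $0<|z|<r_0$.
\end{lemma}

\begin{proof}
In polar coordinates $(r,\theta)$, with $k=1+\mu$, the equation for $\Phi$ reads $\frac12(k^2+\dot k-1)-ak-\i c=0$. Equivalently,
$$
\dot\mu=-2(\mu-\lambda)+2a\mu-\mu^2 .
$$
It therefore suffices to solve
$$
\mu(r)=\lambda(r)+\int_0^r\Big(\frac sr\Big)^2\big(2a\mu-\mu^2-\dot\lambda\big)(s)\,\frac{\dif s}s .
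$$
On the set of continuous $\mu$ with $|\mu-\lambda|\leq3\ell^2$, the last bracket is bounded by $5\ell^2$. Since $\ell$ is nondecreasing, the right-hand side maps this set into itself. It is a contraction in the supremum norm, and its fixed point satisfies \eqref{mu}.
\end{proof}

With the Wirtinger derivatives $\p=\p_z$ and $\bar\p=\p_{\bar z}$, we have
\begin{align}\label{dPhi}
\p\Phi=g\,\big(1+\tfrac\mu2\big),\qquad\bar\p\Phi=\frac{g\mu}2\,\frac z{\bar z}.
\end{align}
The function $|g|$ is increasing, so Lemma \ref{L1}(i) applies to $\Phi$. It also applies to $|z|$.

\section{A Lyapunov function for two solutions}

Let $X,Y$ satisfy, up to a stopping time,
\begin{align}\label{XY}
\dif X=(b(X)+f)\,\dif t+\dif B,\qquad\dif Y=(b(Y)+f')\,\dif t+\dif B .
\end{align}
The bounded progressive processes $f,f'$ will represent the forces exerted by the other particles. Put
$$
D=X-Y,\qquad R=|X|+|Y|,\qquad\xi=\frac{|D|^2}{R^2}\in[0,1],\qquad\omega=\frac1{|X||Y|}\geq\frac4{R^2}.
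$$
By Lemma \ref{L1}, $\omega$ is finite at almost every time, and
$$
\cA R\leq\tfrac12R\omega+|f|+|f'|,\qquad\Gamma(R)=\Big|\frac X{|X|}+\frac Y{|Y|}\Big|^2=(R^2-|D|^2)\,\omega .
$$
If $f=f'=0$, then $\cA R=(\frac12-\bar a)R\omega$, where $\bar a=\big(a(|X|)|Y|+a(|Y|)|X|\big)/R$. Hence, while $R>0$,
\begin{align}\label{logR}
\cA\log R=\big(\tfrac\xi2-\bar a\big)\omega,\qquad\Gamma(\log R)=(1-\xi)\,\omega .
\end{align}

Set $\varsigma=1$ if $|\vartheta|>\frac\pi4$ and $\varsigma=-1$ if $|\vartheta|<\frac\pi4$. The next proposition is the core of the paper.

\begin{proposition}\label{P2}
There are $\eps_1,c_0,C_0>0$, depending only on $\vartheta$, with the following property. If {\bf (H)} holds with $\ell\leq\eps_1$, then there is a function $V=V(X,Y)$, defined for $D\neq0$ and $R\leq r_0$, such that
\begin{align}\label{V1}
\log|D|+\tfrac12\log R-C_0\leq V\leq\log|D|+C_0 .
\end{align}
While $D\neq0$ and $R<r_0$, it is an It\^o process with
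\begin{align}\label{V2}
\begin{split}
\varsigma\,\cA V&\geq c_0\,\ell(R)^2\omega-C_0\Big(\frac{|f|+|f'|}R+\frac{|f-f'|}{|D|}\Big),\\
\Gamma(V)&\leq C_0\,\ell(R)^2\omega .
\end{split}
\end{align}
\end{proposition}

\begin{proof}
In this proof $\ell$ and $g$ without argument mean $\ell(R)$ and $g(R)$. The constants in $C$ and $O(\cdot)$ are absolute. We take $f=f'=0$ until Step 5. Put
$$
U=\Phi(X)-\Phi(Y),\qquad A_1=\p\Phi(X)-\p\Phi(Y),\qquad A_2=\bar\p\Phi(X)-\bar\p\Phi(Y).
$$
By Lemma \ref{L2}, $\dif U=A_1\dif B+A_2\dif\bar B$. Since $(\dif B)^2=0$ and $\dif B\,\dif\bar B=2\dif t$, we have, while $U\neq0$,
\begin{align}\label{logU}
\cA\log|U|=-2\Re\frac{A_1A_2}{U^2},\qquad\Gamma(\log|U|)\leq\frac{(|A_1|+|A_2|)^2}{|U|^2}.
\end{align}

{\bf (Step 1: global bounds).} Say $r_1:=|X|\geq r_2:=|Y|$. By \eqref{mu},
$$
|g(r)/g(r')-1|\leq C\ell\log(r'/r),\qquad 0<r\leq r'\leq R .
$$
We write $U=g(r_1)\big[D+Y(1-g(r_2)/g(r_1))\big]$ and use $r_2\log(r_1/r_2)\leq r_1-r_2\leq|D|$. This gives
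\begin{align}\label{UD}
U=gD\,(1+O(\ell)).
\end{align}
By \eqref{dPhi} and the inequality $\log(r_1/r_2)\leq(r_1-r_2)/\sqrt{r_1r_2}$,
$$
|A_1|\leq C\ell|g|\log(r_1/r_2)\leq C\ell|g||D|\sqrt\omega .
$$
Moreover,
\begin{align}\label{A12}
|A_1|\leq C|g||D|/R,\qquad|A_2|\leq C\ell|g||D|/R .
\end{align}
For $\xi\geq\frac1{100}$ these two bounds are immediate from \eqref{dPhi}. For smaller $\xi$ they follow from the mean value theorem. Thus both quantities in \eqref{logU} are $O(\ell^2\omega)$.

{\bf (Step 2: nearby points).} Let $M=(X+Y)/2$ and $w=M/D=|w|\e^{\i\theta}$, with $\theta=0$ if $w=0$. Suppose that $\xi\leq\frac1{100}$, and put $\epsilon=\ell+\sqrt\xi$. Then $|w|\geq4$ and $\omega=|M|^{-2}(1+O(\epsilon))$. Every $z$ on the segment $[Y,X]$ satisfies $z=M(1+O(\epsilon))$ and $\frac25R\leq|z|\leq R$. By \eqref{ell} and \eqref{mu}, it also satisfies
$$
\mu(|z|)=\e^{\i\vartheta}\ell\,(1+O(\ell)),\qquad g(|z|)=g\,(1+O(\ell)).
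$$
The derivatives of $\log|z|$ and $z/\bar z$ in the direction $D$ are $\Re(D/z)$ and $2\i(z/\bar z)\Im(D/z)$. Integrating the derivative of \eqref{dPhi} along the segment, we obtain
$$
A_1=g\,\e^{\i\vartheta}\ell\Big[\Re\frac1w+\frac{O(\epsilon)}{|w|}\Big],\qquad
A_2=g\,\e^{\i\vartheta}\ell\,\frac M{\bar M}\Big[\i\Im\frac1w+\frac{O(\epsilon)}{|w|}\Big].
$$
Now $(M/\bar M)D^{-2}=\e^{2\i\theta}|D|^{-2}$ and $\i\e^{2\i\theta}\sin2\theta=\frac12(\e^{4\i\theta}-1)$. So \eqref{logU} and \eqref{UD} give
\begin{align}\label{main}
\cA\log|U|=\ell^2\omega\Big[\tfrac12\cos(2\vartheta+4\theta)-\tfrac12\cos2\vartheta+O(\ell+\sqrt\xi)\Big].
\end{align}
By Step 1, this identity also holds for $\xi>\frac1{100}$.

{\bf (Step 3: removing the oscillation).} Define the smooth bounded function
$$
\Theta(w)=\tfrac1{16}\big(1-\mathfrak c(|w|)\big)\cos(2\vartheta+4\theta).
$$
We have $|\nabla^j\Theta|\leq C|w|^{-j}$ for $j=1,2$. For $|w|\geq2$ we have $\frac12\Delta\Theta=-\frac12|w|^{-2}\cos(2\vartheta+4\theta)$.

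On the support of $\Theta$, the segment $[Y,X]$ stays at distance at least $R/6$ from $0$. There $|\cA M|\leq C\ell/R$ and $|\cA D|\leq C\ell|D|/R^2$. The process $D$ has no martingale part, so $\dif w=\dif B/D+O(\ell|w|/R^2)\dif t$. Consequently
$$
\cA\Theta(w)=\omega\Big[-\tfrac12\cos(2\vartheta+4\theta)+O(\ell+\sqrt\xi)\Big],\qquad\Gamma(\Theta(w))\leq C\omega .
$$
By \eqref{ell}, the first two derivatives of $\ell^2$ with respect to $\log R$ are $O(\ell^3)$. Using \eqref{logR} and \eqref{main}, we get
\begin{align}\label{sum}
\cA\big(\log|U|+\ell^2\Theta(w)\big)=\ell^2\omega\Big[-\tfrac12\cos2\vartheta+O(\ell+\sqrt\xi)\Big].
\end{align}

{\bf (Step 4: distant points).} Let $\Lambda(R)=-\int_R^{r_0}\ell(r)^2\dif r/r$. By \eqref{logR} and $\bar a\leq\ell$,
$$
\cA\Lambda(R)=\ell^2\omega\big[\tfrac\xi2+O(\ell)\big],\qquad\Gamma(\Lambda(R))\leq\ell^4\omega .
$$
For a constant $C_1$ to be chosen, define
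$$
V:=\log|U|+\ell(R)^2\Theta(w)+\varsigma\,C_1\Lambda(R).
$$
Since $-\varsigma\cos2\vartheta=|\cos2\vartheta|$, \eqref{sum} gives
$$
\frac{\varsigma\cA V}{\ell^2\omega}\geq\frac{|\cos2\vartheta|}2-C\sqrt\xi+\frac{C_1\xi}2-C(1+C_1)\ell
\geq\frac{|\cos2\vartheta|}2-\frac{C^2}{2C_1}-C(1+C_1)\ell .
$$
We first choose $C_1$ large and then $\eps_1\leq1/C_1$ small. The right-hand side is then at least $c_0:=\frac14|\cos2\vartheta|$, and $\Gamma(V)\leq C\ell^2\omega$. Next,
$$
\log|g(R)|+\varsigma C_1\Lambda(R)=-\int_R^{r_0}\big(\Re\mu(r)+\varsigma C_1\ell(r)^2\big)\frac{\dif r}r .
$$
For small $\eps_1$ the bracket lies in $[0,\frac12]$. Together with \eqref{UD}, this proves \eqref{V1}.

{\bf (Step 5: the forces).} They do not affect $\Gamma(V)$. They add
$$
\big(\nabla\Phi(X)-\nabla\Phi(Y)\big)f+\nabla\Phi(Y)(f-f')
$$
to $\cA U$. By \eqref{UD} and \eqref{A12}, this changes $\cA\log|U|$ by at most $C(|f|/R+|f-f'|/|D|)$. They change $\cA\Theta(w)$ by at most $C((|f|+|f'|)/R+|f-f'|/|D|)$, and $\cA\log R$ by at most $(|f|+|f'|)/R$. This proves \eqref{V2}.
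\end{proof}

We now fix
\begin{align}\label{p}
p:=\min\{\tfrac12,\,c_0/C_0\},\qquad\eps_0:=\min\{\eps_1,\,p/4\}.
\end{align}
The exponent $p$ depends only on $\vartheta$, and $p>2\eps_0$. This inequality is what allows us to control the other particles.

\section{Pathwise uniqueness: Proof of Theorems \ref{T1}(i) and \ref{T2}(i)}

In this section $|\vartheta|<\frac\pi4$ and $\ell\leq\eps_0$. For $X,Y$ as in \eqref{XY}, put
$$
J_t=\int_0^t\big(|X|^{p-2}+|Y|^{p-2}\big)\dif s .
$$
By Lemma \ref{L1}(ii) and \eqref{p}, $J$ is finite and continuous while $R<r_0$. Since $R\omega=|X|^{-1}+|Y|^{-1}$, we have $R^p\omega\leq\dif J/\dif t$. The next lemma says that a perturbation of size $q$ produces an error of size $q$, even across collisions.

\begin{lemma}\label{L3}
Let $L\geq1$. There are $\delta_0,C>0$, depending only on $b$ and $L$, with the following property. Let $q\in(0,1)$, $\delta\leq\delta_0$ and $X_0=Y_0=0$. Let $\tau$ be a stopping time up to which \eqref{XY} holds and
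$$
R+J\leq\delta,\qquad|f|+|f'|\leq L,\qquad|f-f'|\leq L(|D|+q).
$$
Then $\mP\big(\sup_{t\leq\tau}R_t^{1/2}|D_t|>Cq\big)\leq C\delta$.
\end{lemma}

\begin{proof}
Let $G=\e^{p(V-C_0)}$, with $G=0$ when $D=0$. By \eqref{V1},
\begin{align}\label{G}
C^{-1}\big(R^{1/2}|D|\big)^p\leq G\leq|D|^p .
\end{align}
For $\eta\in(0,1)$, let $F=q^p(R+\eta)^p$. On $\{G\geq F\}$ we have
\begin{align}\label{zone}
R\geq|D|\geq q(R+\eta).
\end{align}
There \eqref{V2} and \eqref{p} give
$$
\cA G=pG\big(\cA V+\tfrac p2\Gamma(V)\big)\leq pG\Big(-\frac{2c_0\,\ell(R)^2}{R^2}+\frac CR\Big).
$$
The condition $\dot\ell\leq\ell^2$ implies $\ell(R)\geq1/(C+\log(1/R))$. So $\cA G\leq0$ on $\{G\geq F\}$, provided $\delta_0$ is small.

Fix a convex $C^2$ function $\psi$ with $\psi=2$ on $[0,1]$ and $\psi(x)=x$ for $x\geq3$. Then $\psi(x)\geq x$, $\psi'\geq0$ and $0\leq\psi-x\psi'\leq2$. Put $H=F\psi(G/F)\geq G$. In a neighbourhood of any time at which $D=0$ we have $H=2F$. Hence $H$ is an It\^o process on the whole of $[0,\tau]$. With $x=G/F$,
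$$
\cA H=\psi'(x)\cA G+\big(\psi(x)-x\psi'(x)\big)\cA F+\tfrac12x^2\psi''(x)\,F\,\Gamma(\log G-\log F).
$$
The first term is nonpositive. By concavity, $\cA F\leq pq^p(R+\eta)^{p-1}\cA R\leq Cq^pR^p\omega$. The third term vanishes unless $1\leq x\leq3$. In that case \eqref{zone} holds and $\Gamma(\log G-\log F)\leq C\omega$. Altogether,
$$
\cA H\leq Cq^p\min\{R+\eta,\,R/q\}^p\,\omega .
$$
Since $H\geq0$ and $H_0=2(q\eta)^p$, the maximal inequality yields
$$
\mP\Big(\sup_{t\leq\tau}G_t>q^p\Big)\leq2\eta^p+C\,\mE\int_0^\tau\min\{R+\eta,\,R/q\}^p\,\omega\,\dif t .
$$
The integrand is dominated by $q^{-p}\dif J/\dif t$. As $\eta\downarrow0$, the right-hand side therefore tends to $C\,\mE\int_0^\tau R^p\omega\,\dif t\leq C\delta$. We conclude by \eqref{G}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Near the origin, $K(2z)/N$ agrees with a drift $b$ satisfying {\bf (H)} with constant $\ell=|\alpha+\i\beta|/(2N)<\eps_0$. Take two solutions with the same initial value and noise. Let $S$ be the infimum of the times at which they differ. Suppose that, with positive probability, $S$ occurs before the first triple collision and before either solution ends.

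The two solutions agree at time $S$, and the particles that coincide at that time form a family $\mathcal P$ of disjoint pairs, possibly empty. We condition on an $\cF_S$-event of positive probability on which $\mathcal P$ is fixed, the configuration is bounded, and all other distances are bounded below. Then we shift time so that $S=0$.

For $j=\{i,k\}\in\mathcal P$, let $Z_j=(X^i-X^k)/2$. Let $Q$ collect the midpoints of these pairs and the positions of the remaining particles. We mark the second solution with a tilde. Until one of the solutions leaves a small ball around the common starting point,
$$
\dif Z_j=\big(b(Z_j)+f_j(Q,Z)\big)\dif t+\dif B_j,\qquad\dif Q=h(Q,Z)\,\dif t+\dif B' .
$$
Here $B_j$ is a standard Brownian motion, and $B'$ is a fixed linear image of the noise. The functions $f_j$ and $h$ are smooth with uniformly bounded derivatives, because the singular forces cancel in the equations for the midpoints.

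Changing $Z_l$ into $-Z_l$ exchanges the two members of the pair $l$. So $h$ is even in each $Z_l$, and $f_j$ is even in $Z_l$ for $l\neq j$. The corresponding derivatives are therefore $O(|Z_l|)$. Let $D_j,R_j,J_j$ be the quantities associated with $(Z_j,\tilde Z_j)$, and set
$$
\Delta=|Q-\tilde Q|+\sum_{j\in\mathcal P}R_j|D_j| .
$$
Then, for some constant $L$,
\begin{align}\label{Lip}
|f_j|+|\tilde f_j|\leq L,\qquad|f_j-\tilde f_j|\leq L(|D_j|+\Delta),\qquad|h-\tilde h|\leq L\Delta .
\end{align}
Note that $\Delta=0$ if and only if the two solutions agree.

Let $\tau_\delta>0$ be the first time at which $t+\sum_j(R_j+J_j)$ reaches $\delta$, or one of the solutions leaves the ball or ends. Let $\tau^q$ be the first time at which $\Delta\geq q$. We apply Lemma \ref{L3} to each pair, with $\tau=\tau_\delta\wedge\tau^q$. Outside an event of probability $C\delta$, we have on $[0,\tau]$
$$
\sum_jR_j|D_j|\leq C\delta^{1/2}q,\qquad|Q-\tilde Q|\leq L\delta q,
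$$
where the second bound comes from \eqref{Lip}. For small $\delta$, independent of $q$, this gives $\Delta\leq q/2$ on $[0,\tau]$. Hence $\tau^q>\tau_\delta$ outside that event, and
$$
\mP\Big(\sup_{t\leq\tau_\delta}\Delta_t\geq q\Big)\leq C\delta,\qquad q\in(0,1).
$$
Letting $q\downarrow0$, we see that the solutions differ somewhere in $[0,\tau_\delta]$ with probability at most $C\delta$. By the definition of $S$ this probability is $1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Two solutions can only separate at a time when both are at $0$. The preceding argument, with one pair and no $Q$, shows that they do not. Strong existence follows from Proposition \ref{P1} and the Yamada--Watanabe theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The first assertion is Theorem \ref{T2}(i) with $\alpha=\chi/(2\pi)$ and $\beta=0$. For the second we use the following result of Fournier and Jourdain \cite{FJ}. If $N>\max\{2,\chi/(2\pi)\}$ and $\chi\leq8\pi(N-2)/(N-1)$, then for the stated initial data there is a global weak solution without triple collisions.

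By the Yamada--Watanabe construction, any other solution with the same initial law can be coupled with this one, using the same initial value and noise. The two coincide by the first assertion, so no solution has a triple collision. Thus pathwise uniqueness holds for all times, and the solution is strong.
\end{proof}

\section{Non-uniqueness: Proof of Theorems \ref{T1}(ii) and \ref{T2}(ii), (iii)}

In this section we make the assumptions of Theorem \ref{T1}(ii), with $\ell\leq\eps_0$. Fix any $r_*\in(0,r_0)$ so small that
\begin{align}\label{r*}
u_*:=\log(1/r_*)\geq\max\{16,\,2C_0+2\},\qquad a(r)\geq\frac3{\log(1/r)}\ \text{ for }r\leq r_* .
\end{align}

\begin{proposition}\label{P3}
\begin{enumerate}[(i)]
\item A solution of \eqref{SDE} with $0<|Z_0|<r_*$ reaches $0$ before leaving the disc of radius $r_*$ with positive probability.
\item There are $T>0$ and two solutions $X,Y$, started at $0$ and driven by the same Brownian motion, such that with positive probability $X_t\neq Y_t$ and $\sup_{s\leq t}R_s\leq r_*$ for some $t\leq T$.
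\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $\cA|Z|^2=2-2a\geq1$, the exit time of the disc has expectation at most $r_*^2$. Put $u=\log(1/|Z|)$. Before $Z$ exits or reaches $0$,
$$
\cA(u^{-3})=3u^{-4}|Z|^{-2}\big(\tfrac2u-a\big)\leq0 .
$$
So the probability of exiting first is at most $(u_*/u_0)^3<1$.

(ii) Let $0<\delta<r_*^2$. By the Yamada--Watanabe construction, there are solutions with $X_0=0$ and $Y_0=\delta$ driven by the same Brownian motion. Let $\zeta$ be the first time at which $R=r_*$. As in (i), $\mE\zeta\leq r_*^2$. We now write $u=\log(1/R)$.

{\bf (Step 1: the solutions do not merge).} By \eqref{V2} and \eqref{p},
$$
\cA\e^{-pV}=p\,\e^{-pV}\big(-\cA V+\tfrac p2\Gamma(V)\big)\leq0
$$
until $\zeta$ or the first zero of $D$. A nonnegative local supermartingale cannot tend to infinity, and $V\to-\infty$ as $D\to0$ by \eqref{V1}. Hence $D\neq0$ on $[0,\zeta]$ a.s.

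{\bf (Step 2: a bounded submartingale).} By \eqref{logR},
$$
\cA(u^{-3})\leq3u^{-4}\omega\big(\tfrac\xi2-\bar a+\tfrac2u\big).
$$
If $\xi\leq\frac14$, then $|X|,|Y|\geq R/4$, so $\bar a\geq3/(u+\log4)\geq2/u$. If $\xi>\frac14$, then $2/u\leq\frac18\leq\xi/2$. In both cases
\begin{align}\label{loss}
\cA(u^{-3})\leq3\,\xi u^{-4}\omega .
\end{align}
On the other hand, \eqref{V1} and \eqref{r*} give $V\leq-1$ and $|V|\leq2u+\frac12\log(1/\xi)$. Therefore $\xi V^2\leq9u^2$. The function $x\mapsto-1/x$ is increasing and convex on $(-\infty,0)$, and $\ell(R)\geq a(R)\geq3/u$. So \eqref{V2} yields
\begin{align}\label{gain}
\cA\frac1{|V|}\geq\frac{c_0\,\ell(R)^2\omega}{V^2}\geq c_0\,\xi u^{-4}\omega .
\end{align}
By \eqref{loss} and \eqref{gain}, the process
$$
\Psi=\frac3{c_0|V|}-\frac1{u^3}
$$
is a bounded submartingale on $[0,\zeta]$.

{\bf (Step 3: uniform separation).} Since $\mE\Psi_\zeta\geq\Psi_0\geq-(\log(1/\delta))^{-3}$ and $\delta<r_*^2$, we obtain
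$$
\mE\frac1{|V_\zeta|}\geq\frac{c_0}{6u_*^3}.
$$
We also have $|V_\zeta|\geq\max\{1,\log(1/|D_\zeta|)-C_0\}$. Hence there are $d_0,c_1>0$, independent of $\delta$, such that $\mP(|D_\zeta|\geq d_0)\geq2c_1$. Take $T=r_*^2/c_1$, so that $\mP(\zeta>T)\leq c_1$. Then the event
$$
\Big\{\text{for some }t\leq T:\ |D_t|\geq d_0\ \text{ and }\ \sup_{s\leq t}R_s\leq r_*\Big\}
$$
has probability at least $c_1$. This event is closed in path space. By Proposition \ref{P1}, a limit point as $\delta\downarrow0$ is a pair of solutions started at $0$ and driven by one Brownian motion. Under its law the event still has probability at least $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Fix an initial law. The drift is smooth outside $0$. So, by the support theorem and Proposition \ref{P3}(i), a solution reaches $0$ with positive probability. We continue it from that time with an independent copy of the pair in Proposition \ref{P3}(ii). This produces two different solutions with the same initial value and noise.

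The noise is a function of the solution, since $B=Z-Z_0-\int b(Z)\dif t$. By Proposition \ref{P1}, the joint law of $(Z,B)$ is therefore unique. If one solution were a function of $(Z_0,B)$, every solution would be that same function. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii) and (iii)]
For (iii), take an odd compactly supported kernel, smooth outside $0$, with
$$
K(x)=-\frac{3+4\i}{\bar x}\cdot\frac{\log\log(1/|x|)}{\log(1/|x|)}
$$
near the origin. It belongs to $L^2$. Near $0$, the field $K(2z)/N$ has the form in {\bf (H)}, with
$$
\cos\vartheta=\frac35,\qquad\ell(r)=\frac5{2N}\,\frac{\log v}v,\qquad v=\log\frac1{2r}.
$$
For every $N$, \eqref{ell} holds for small $r$. Moreover $\ell(0+)=0$ and $a(r)\log(1/r)\to\infty$ as $r\downarrow0$. Thus, in both (ii) and (iii), $K(2z)/N$ agrees near $0$ with a drift $b$ satisfying the assumptions of Theorem \ref{T1}(ii). Choose $r_*$ as in \eqref{r*}, and so small that the two fields agree on the disc of radius $2r_*$.

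Let $K$ be supported in the disc of radius $\rho_K$. Starting from distinct points, the system has smooth coefficients until the first collision. By the support theorem, with positive probability it reaches, before any collision, a configuration in which $Z=(X^1-X^2)/2$ satisfies $0<|Z|<r_*$ and all other distances exceed $\rho_K+4$.

From then on, consider the midpoint of the pair and the other $N-2$ particles. As long as $|Z|<2r_*$ and none of these has moved by $1$, they are Brownian motions independent of the noise of $Z$, and $Z$ solves \eqref{SDE}. With positive probability they move by less than $1$ during any given time interval. By Proposition \ref{P3}(i), $Z$ therefore reaches $0$ during this stage with positive probability. We then continue $Z$ in the two ways given by Proposition \ref{P3}(ii), keeping all other coordinates the same. With positive probability the two resulting solutions of \eqref{PS} differ before the stage ends, and no triple collision has occurred by then.
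\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M.~T. Barlow, One dimensional stochastic differential equations with no strong solution. J. London Math. Soc. 26 (1982).

\bibitem{BJW} D. Bresch, P.-E. Jabin and Z. Wang, Mean field limit and quantitative estimates with singular attractive kernels. Duke Math. J. 172 (2023).

\bibitem{CP} P. Cattiaux and L. P\'ed\`eches, The 2-D stochastic Keller--Segel particle model: existence and uniqueness. ALEA 13 (2016).

\bibitem{FM} J. Fontbona and M. Martinez, Paths clustering and an existence result for stochastic vortex systems. J. Stat. Phys. 128 (2007).

\bibitem{FJ} N. Fournier and B. Jourdain, Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes. Ann. Appl. Probab. 27 (2017).

\bibitem{FT} N. Fournier and Y. Tardy, Collisions of the supercritical Keller--Segel particle system. J. Eur. Math. Soc. 27 (2025).

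\bibitem{GV} K. Gaw\c{e}dzki and M. Vergassola, Phase transition in the passive scalar advection. Physica D 138 (2000).

\bibitem{HRZ} Z. Hao, M. R\"ockner and X. Zhang, Strong convergence of propagation of chaos for McKean--Vlasov SDEs with singular interactions. SIAM J. Math. Anal. 56 (2024).

\bibitem{HR} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs. Preprint (2026).

\bibitem{Kh} R. Khasminskii, \emph{Stochastic Stability of Differential Equations}, 2nd ed. Springer, 2012.

\bibitem{KM} D. Kinzebulatov and K.~R. Madou, Strong solutions of SDEs with singular (form-bounded) drift via R\"ockner--Zhao approach. Preprint (2023).

\bibitem{Kr21} N.~V. Krylov, On strong solutions of It\^o's equations with $\sigma\in W^1_d$ and $b\in L_d$. Ann. Probab. 49 (2021).

\bibitem{Kr23} N.~V. Krylov, On strong solutions of It\^o's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$. Ann. Probab. 51 (2023).

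\bibitem{KR} N.~V. Krylov and M. R\"ockner, Strong solutions of stochastic equations with singular time dependent drift. Probab. Theory Related Fields 131 (2005).

\bibitem{LJ} Y. Le Jan, On isotropic Brownian motions. Z. Wahrsch. Verw. Gebiete 70 (1985).

\bibitem{Os} H. Osada, A stochastic differential equation arising from the vortex problem. Proc. Japan Acad. Ser. A 61 (1985).

\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed. Springer, 1999.

\bibitem{RZ} M. R\"ockner and G. Zhao, SDEs with critical time dependent drifts: strong solutions. Probab. Theory Related Fields (2025).

\bibitem{Ta} Y. Tardy, Existence, uniqueness, Feller property and Dirichlet form of the Keller--Segel particle system up to blow up. arXiv:2611.08207.

\bibitem{Ts} B. Tsirelson, An example of a stochastic differential equation having no strong solution. Theory Probab. Appl. 20 (1975).

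\bibitem{Zv} A.~K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift. Math. USSR-Sb. 22 (1974).

\end{thebibliography}

\end{document}
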